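\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[subsubsection]{Remark}
\newtheorem{expl}[subsubsection]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator*{\holim}{holim}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
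\newcommand{\bM}{\mathbf{M}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\hq}{/\!\!/}

\title{Stable cohomology of $\Aut(F_n)$ with coefficients in representation varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Motivated by the dynamics of $\Aut(F_n)$ on character varieties, we compute the stable cohomology of $\Aut(F_n)$ with coefficients in the coordinate ring of $\Hom(F_n,G)$, for every complex affine algebraic group $G$. When $G$ is connected, the answer is
\[
H^*(\Aut(F_n);\cO(G^n))\simeq \Sym H^{>0}(G,\C)
\]
in a range of degrees growing linearly with $n$. For connected reductive $G$, it follows that the cohomology of $\Out(F_n)$ with coefficients in the coordinate ring of the character variety vanishes in degrees $0<q\le (n-3)/6$.

The computation rests on a discrete counterpart. For any finitely generated group $\Pi$, the stabilizers of the surjections $F_n\to\Pi$ have stable rational homology $\Sym H_{>0}(\Pi;\Q)$. We prove this with a complex of forested graphs in which edges may be deleted. Our results extend the rational form of Galatius' theorem and the computations of Djament, Randal-Williams and Vespa for polynomial coefficients.
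\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $F_n$ be the free group of rank $n$ and $G$ a complex affine algebraic group. The group $A_n=\Aut(F_n)$ acts on the representation variety $\Hom(F_n,G)=G^n$, and hence on its coordinate ring. We are interested in the cohomology groups
\[
H^q(A_n;\cO(G^n)),\qquad n\gg q.
\]
They arise in two subjects, which we recall in \S\ref{sss:poly} and \S\ref{sss:dyn}. The statements of our results, in \S\ref{ss:main}, can be read independently.

\subsubsection{Stable cohomology}\label{sss:poly}
Hatcher and Vogtmann \cite{HV} showed that $H^q(A_n;\Q)$ is independent of $n$ for $n\gg q$, and Galatius \cite{Ga} proved that its stable value is zero for $q>0$. The stable cohomology with coefficients in polynomial functors of $F_n$ has since been studied in depth \cite{DV,RW,Dj,Ve}. A typical example is a tensor power of the abelianization.

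The other basic class of functors on free groups consists of the exponential functors, which take free products to tensor products. They correspond to commutative Hopf algebras; see \cite{CK,PV} for the resulting representations and their duals. Over $\C$, the finitely generated Hopf algebras give exactly the modules $\cO(G^n)$. These are unions of polynomial functors only when $G$ is unipotent, so the usual stability theorems do not apply to them.

\subsubsection{Dynamics on character varieties}\label{sss:dyn}
Goldman \cite{Go} conjectured, and Gelander \cite{Ge} proved, that $A_n$ acts ergodically on $K^n$ for $n\ge3$ and any compact connected Lie group $K$. In particular $H^0(A_n;\cO(G^n))=\C$ for connected reductive $G$. Vanishing of the higher cohomology is an algebraic analogue of ergodicity in higher degrees. For mapping class groups, Andersen and Villemoes \cite{AV} proved such a vanishing for $q=1$ and $G=\mathrm{SL}_2$. Their proof uses the basis of multicurves, which has no counterpart for $A_n$.

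\subsection{The goal of this paper}
We prove that the groups $H^q(A_n;\cO(G^n))$ stabilize and determine their stable value, with no hypothesis on $G$ or $q$. To our knowledge, for connected reductive $G\neq1$ this had not been done in any positive degree.

\subsection{The main results}\label{ss:main}

\subsubsection{Arbitrary groups}
Let $G^\circ$ be the identity component of $G$. We write $H^*(G)$ for the cohomology of the trivial module in the category of algebraic representations of $G$. If $\mathfrak{u}$ is the Lie algebra of the unipotent radical and $L$ is a Levi subgroup, then $H^*(G)=H^*(\mathfrak{u})^L$.

Let $\ell$ be the maximal number of strict inclusions in a chain of subgroups of $G/G^\circ$. Put
\[
d=\begin{cases}3&\text{if $G$ is connected and reductive,}\\ \dim G+2\ell+1&\text{otherwise.}\end{cases}
\]

\begin{thm}\label{thm:main}
For every complex affine algebraic group $G$ and all $n\ge(d+3)q+d$,
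\[
H^q(A_n;\cO(G^n))\simeq\bigoplus_{G^\circ\le G'\le G}\big(\Sym H^{>0}(G')\big)^q .
\]
The summand indexed by $G'$ comes from the components of $G^n$ whose image in $(G/G^\circ)^n$ generates $G'/G^\circ$. The isomorphism is equivariant for automorphisms of $G$ that induce the identity on $G/G^\circ$.
\end{thm}

\begin{rmk}
The range has to depend on $G$. For $G=\mathbb{G}_a^n$, the square of the determinant is a non-constant invariant function on $G^n$. We do not claim that our range is optimal.
\end{rmk}

\begin{expl}
Let $G$ be a maximal unipotent subgroup of a semisimple group. By Kostant's theorem, the stable cohomology has one free generator for each element $w\ne1$ of the Weyl group, in degree equal to the length of $w$. For a Borel subgroup there are no generators.
\end{expl}

\subsubsection{The case of reductive groups}
For reductive groups the answer is trivial. When they are also connected, the range does not depend on the group.

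\begin{cor}\label{cor:red}
Let $G$ be connected and reductive. For $q>0$ and $n\ge6q+3$,
\[
H^q(\Aut(F_n);\cO(G^n))=0,\qquad H^q(\Out(F_n);\cO(G^n\hq G))=0 .
\]
\end{cor}

Non-zero classes appear when one allows coefficients in tautological vector bundles on $G^n$; see \S\ref{ss:ex}.

\subsubsection{A discrete counterpart}
Let $\Pi$ be a finitely generated group. Choose a surjection $F_m\to\Pi$ and extend it to $F_n$, $n\ge m$, by sending the new generators to $1$. Let $A_n(\Pi)\subseteq A_n$ be the stabilizer of this homomorphism.

\begin{thm}\label{thm:discrete}
For every finitely generated group $\Pi$, there is an isomorphism of graded vector spaces
\[
\colim_n H_*(A_n(\Pi);\Q)\simeq\Sym H_{>0}(\Pi;\Q).
\]
\end{thm}

For $\Pi=1$ this is the rational form of Galatius' theorem, which our argument reproves. Theorem \ref{thm:main} is deduced from the case where $\Pi$ is free, by letting $\Pi$ vary and pairing the result with the functor $\Pi\mapsto\cO(\Hom(\Pi,G))$.

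\subsection{Relation to other work}

\subsubsection{Polynomial coefficients}
For a vector group $G$, the stable value in Theorem \ref{thm:main} is equivalent to the computation of the stable cohomology of the tensor powers of $H_1(F_n;\Q)$. That computation is due to Randal-Williams \cite{RW} and to Djament and Vespa \cite{Dj,Ve}. Stable ranges independent of the polynomial degree were obtained by Miller--Patzt--Petersen--Randal-Williams \cite{MPPR}.

Randal-Williams' argument uses a version of Galatius' theorem for graphs mapping to a simply connected space. Theorem \ref{thm:discrete} is the rational statement for the space $B\Pi$. Djament \cite{Dj} studies free groups mapping to a free group $\Pi$ and relates them to $\Omega^\infty\Sigma^\infty B\Pi$, in order to compute with polynomial coefficients. We follow him in treating $\Pi$ as a variable.

\subsubsection{Surfaces and finite groups}
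For mapping class groups, the analogue of Theorem \ref{thm:discrete} comes from the work of Galatius--Randal-Williams \cite{GRW}, and homological stability for the corresponding stabilizers was proved by Putman \cite{Pu}. For finite $G$, the case $q=1$ of Theorem \ref{thm:main} follows from property (T) for $A_n$ \cite{KKN}.

\subsubsection{Methods}
The proof of stability adapts the argument of Ellenberg--Venkatesh--Westerland for Hurwitz spaces \cite{EVW}, with regular functions in place of functions on a finite set. The change of free generator in Lemma \ref{lem:arrow} is a variant of a device of Djament--Vespa \cite{DV}. Our graph complex is built on the forested graph complex of Conant--Vogtmann \cite{CoV}. Differentials that change the number of loops appear in \cite{KWZ}, and the cancellation of univalent and bivalent vertices is standard; compare \cite[Proposition 3.4]{Wi}.

\subsection{Questions and future work}

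\subsubsection{The stable range}
The slope $d+3$ depends on $G$, and we do not know whether this is necessary. It would also be interesting to find the first non-zero group $H^q(A_n;\cO(G^n))$, $q>0$, for $G=\mathrm{SL}_2$.

\subsubsection{Positive characteristic}
Our graph complex is used only in characteristic zero. Over $\mathbb{F}_p$, stability already fails for $G=\mathbb{G}_a$ and $q=0$, because of the Dickson invariants. For a split connected reductive group over $\Z$, we expect the stable cohomology with coefficients in $\Z[G^n]$ to be that of the infinite symmetric group.

\section{Preliminaries}

This section fixes notation and states the results that we quote.

\subsection{Conventions}
Homology has complex coefficients unless otherwise indicated; \S\S\ref{ss:marked}--\ref{ss:discrete} work verbatim over $\Q$. The homology of a category is that of its nerve, and $\Sym$ denotes the free graded commutative algebra. If $U$ is an endomorphism of a vector space $V$, then $V[U^{-1}]$ is the colimit of $V$ along $U$.

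We abbreviate $\cO_n=\cO(G^n)$. For a vector space $V$, we regard elements of $V\otimes\cO_n$ as $V$-valued functions on $G^n$.

\subsection{The groups $A_n$}
Each $A_n$ is of type $FP_\infty$ \cite{CuV}. We embed $A_{n-p}$ in $A_n$ using $F_n=F_{n-p}*F_p$.

Let $W_n$ be the following semi-simplicial set. A $(p-1)$-simplex is a decomposition $F_n=F'*\langle t_1\rangle*\dots*\langle t_p\rangle$ together with the ordered generators $t_i$. A face map absorbs one $t_i$ into $F'$. Thus the set of $(p-1)$-simplices is $A_n/A_{n-p}$.

\begin{thm}[{\cite{HV}, \cite[\S5.2]{RWW}}]\label{thm:W}
The reduced homology of $W_n$ vanishes in degrees at most $(n-3)/2$.
\end{thm}

\subsection{Marked graphs}
Graphs are finite and may have loops, multiple edges, and vertices of any valence.

Let $\pi$ be a connected groupoid with objects $0,\dots,s$, such that $\pi(0,0)$ is free of finite rank. A \emph{$\pi$-marked graph} is a connected graph with marked vertices $v_0,\dots,v_s$, not necessarily distinct, and an isomorphism of $\pi$ with the fundamental groupoid on this family of points. A morphism collapses a forest and respects the marking.

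Call a marked graph \emph{reduced} if it has no separating edge and all unmarked vertices have valence at least $3$. Reduced graphs form the spine of Outer space with marked points, which is contractible \cite{CuV,Ha}; see also \cite{CHKV}.

\begin{lem}\label{lem:contractible}
The category of all $\pi$-marked graphs is contractible.
\end{lem}
\begin{proof}
Collapsing all separating edges is a functor which receives a natural transformation from the identity. We may therefore restrict to graphs without separating edges.

Erasing unmarked bivalent vertices is now a functor to reduced graphs. It is an opfibration: a collapse of the reduced graph lifts by collapsing all edges lying over the collapsed forest. The fiber over a reduced graph is a product over its edges. Each factor is the opposite of the category of non-empty finite ordered sets and order-preserving injections, which is contractible. Quillen's Theorem A concludes.
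\end{proof}

\subsection{Free groups over a group}\label{ss:K}
For a group $\Pi$, let
\[
\bM(\Pi)=\coprod_{n\ge0}\Pi^n\hq A_n
\]
be the groupoid of finitely generated free groups with a homomorphism to $\Pi$. It is symmetric monoidal under free product. Let $K(\Pi)$ be the associated connective spectrum.

Write $[g]$ for the object of rank one given by $g\in\Pi$, and $U$ for multiplication by $[1]$. The classes $[g]$ generate $\pi_0\bM(\Pi)$. Since $[g]*[g]\simeq[g]*[1]$, the rank identifies $\pi_0K(\Pi)$ with $\Z$. The group completion theorem \cite{MS} and the Milnor--Moore theorem give
\begin{equation}\label{eq:gc}
H_*(\bM(\Pi))[\pi_0^{-1}]\simeq H_*(\Omega^\infty K(\Pi))\simeq H[U^{\pm1}],
\qquad H=\Sym\big(\pi_{>0}K(\Pi)\otimes\C\big).
\end{equation}

\section{Stability and the stable cohomology}

We compute the invariant functions in \S\ref{ss:inv} and deduce stability in \S\ref{ss:stab}. The next three subsections concern a discrete group $\Pi$. In \S\ref{ss:marked} we show that marked points do not affect stable homology, in \S\ref{ss:forest} we construct an acyclic graph complex, and in \S\ref{ss:discrete} we combine the two to prove Theorem \ref{thm:discrete}. We return to algebraic groups in \S\ref{ss:proof}, where Theorem \ref{thm:main} is proved, and treat special cases in \S\ref{ss:ex}.

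\subsection{Invariant functions}\label{ss:inv}
Put $Q=G/G^\circ$ and $C_n=\cO_n^{A_n}$.

\begin{lem}\label{lem:inv}
For $n\ge d$, the space $C_n$ consists of the functions that depend only on the subgroup of $Q$ generated by the coordinates. In particular, setting one coordinate equal to $1$ gives an isomorphism $C_n\to C_{n-1}$ for $n>d$.
\end{lem}
\begin{proof}
Let $e=2$ if $G$ is connected reductive, and $e=\dim G$ otherwise. We claim that the $e$-tuples generating a Zariski dense subgroup of $G^\circ$ are Zariski dense in $(G^\circ)^e$.

Let $G_1\subsetneq G^\circ$ be a closed subgroup. The power maps of $G^\circ$ are dominant, so outside a countable union of proper closed subsets an element $x$ has no positive power in $G_1$. The closure of $\langle G_1,x\rangle$ then has larger dimension than $G_1$. This proves the claim for $e=\dim G$. In the reductive case, a very general $x$ generates a dense subgroup of a maximal torus. Only finitely many closed subgroups contain this torus, so a general second element suffices.

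Every tuple in $Q^n$ has a subtuple of length $\ell$ generating the same subgroup $Q'$. Fix generators $q_1,\dots,q_\ell$ of $Q'$. Since $n\ge2\ell$, Nielsen moves can turn $\ell$ other entries into the $q_i$ and then clear the rest. So the components of $G^n$ belonging to $Q'$ form one $A_n$-orbit, represented by the component $Z$ over $(q_1,\dots,q_\ell,1,\dots,1)$.

Let $f\in C_n$ and fix an index $i$. As $n-\ell\ge e+1$, there are $e$ coordinates on $Z$, other than $x_i$, that range over $G^\circ$. The function $f$ is unchanged when $x_i$ is multiplied by a word in these coordinates. By the claim, $f|_Z$ is independent of $x_i$. Hence $f|_Z$ is constant.
\end{proof}

\subsection{Stability}\label{ss:stab}
Put $M^q_n=H^q(A_n;\cO_n)$. Restriction to $A_{n-1}$ gives a map
\[
\Delta\colon M^q_n\to H^q(A_{n-1};\cO_n)=M^q_{n-1}\otimes\cO_1 .
\]
We write $\Delta(x)$ for its value at $x\in G$, and $U=\Delta(1)$. The iterate $\Delta^j$ factors through the cohomology of $A_{n-j}\times A_j$, so it takes values in $M^q_{n-j}\otimes C_j$. In particular the operators $\Delta(x)$ commute.

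\begin{prop}\label{prop:stab}
Let $b(q)=(d+3)q+d$. The map $U\colon M^q_n\to M^q_{n-1}$ is an isomorphism for $n>b(q)$.
\end{prop}

We argue by induction on $q$. The case $q=0$ is Lemma \ref{lem:inv}, so let $q\ge1$.

\subsubsection{The spectral sequence}
The action of $A_n$ on the augmented chain complex of $W_n$ gives a spectral sequence with
\[
E_1^{p,t}(n)=M^t_{n-p}\otimes\cO_p,\qquad
(\delta z)(x_0,\dots,x_p)=\sum_{i=0}^p(-1)^i\Delta(x_i)\,z(x_0,\dots,\widehat{x_i},\dots,x_p).
\]
By Theorem \ref{thm:W}, it converges to zero in total degrees at most $(n-1)/2$.

Define $h\colon E_1^{p,t}(n)\to E_1^{p-1,t}(n-1)$ by setting the first variable equal to $1$. Then $\delta h+h\delta=U\otimes1$. It follows that
\begin{equation}\label{eq:rows}
E_2^{p,t}(n)=0\qquad\text{for } t<q,\quad p\ge1,\quad n-p>b(t).
\end{equation}
Indeed, let $z$ be a cocycle. By induction we can write $hz=Uw$. Then $Uz=\delta hz=U\delta w$, and $U$ is injective, so $z=\delta w$.

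Suppose that $n>b(q)-d=b(q-1)+3$. By \eqref{eq:rows}, all differentials leaving $E_r^{0,q}$ and $E_r^{1,q}$ for $r\ge2$ have zero target, and none enter these groups. Moreover $n\ge4q+1\ge2q+3$, so the abutment vanishes in degrees $q$ and $q+1$. Therefore
\begin{equation}\label{eq:exact}
0\to M^q_n\xrightarrow{\Delta}M^q_{n-1}\otimes\cO_1\xrightarrow{\delta}M^q_{n-2}\otimes\cO_2
\qquad\text{is exact for } n>b(q)-d .
\end{equation}

\subsubsection{Proof of Proposition \ref{prop:stab}}
Let $n>b(q)$, so that \eqref{eq:exact} applies in the ranks $n-d,\dots,n$.

If $Um=0$, then $\Delta^{d+1}m\in M^q_{n-d-1}\otimes C_{d+1}$ vanishes when its last variable is $1$. By Lemma \ref{lem:inv} it is zero, and \eqref{eq:exact} gives $m=0$.

Now let $m'\in M^q_{n-1}$. For $j=d+1,d+2$, let $z_j\in M^q_{n-j}\otimes C_j$ be the unique element that becomes $\Delta^{j-1}m'$ when its last variable is $1$. Both $\Delta z_{d+1}$ and $z_{d+2}$ lie in $M^q_{n-d-2}\otimes\cO_1\otimes C_{d+1}$. They agree when the last variable is $1$, so they are equal.

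We construct $z_j\in M^q_{n-j}\otimes\cO_j$, symmetric in its variables and with $\Delta z_j=z_{j+1}$, by descending induction for $j=d,\dots,0$. The function
\[
\Delta(x')z_{j+1}(x,y_1,\dots,y_j)=z_{j+2}(x',x,y_1,\dots,y_j)
\]
is symmetric in $x$ and $x'$. By \eqref{eq:exact} in rank $n-j$, tensored with $\cO_j$, there is a unique $z_j$ with $\Delta z_j=z_{j+1}$. Uniqueness makes it symmetric.

For $m=z_0$ we obtain $\Delta^dUm=\Delta^dm'$, and hence $Um=m'$. \qed

\subsubsection{}
Let $M^q_\infty=\lim_nM^q_n$. For $x\in G^\circ$, Lemma \ref{lem:inv} gives $\Delta(x)U^{d-1}=U^d$. Thus
\begin{equation}\label{eq:local}
\Delta(x)=U\quad\text{on }M^q_\infty,\qquad x\in G^\circ .
\end{equation}

\subsection{Marked points}\label{ss:marked}
Until the end of \S\ref{ss:discrete}, fix a finitely generated group $\Pi$.

Let $\bE^s$ be the groupoid of pairs $(\pi,u)$ of the following kind. Here $\pi$ is a connected groupoid on the objects $0,\dots,s$ with $\pi(0,0)$ free of finite rank, and $u\colon\pi\to\Pi$ is a functor which is surjective on $\pi(0,0)$. Isomorphisms are the identity on objects. Thus $\bE=\bE^0\subseteq\bM(\Pi)$ is the groupoid of surjections.

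For $0\le i\le s$ and $g\in\Pi$, let $\alpha_{i,g}$ be the endofunctor of $\bE^s$ that freely adjoins an arrow $t\colon0\to i$ with $u(t)=g$. These functors commute up to canonical isomorphism, and $U=\alpha_{0,1}$.

\begin{lem}\label{lem:arrow}
Each $\alpha_{i,g}$ acts invertibly on $H_*(\bE^s)[U^{-1}]$.
\end{lem}
\begin{proof}
Let $\bE^s_j$ be the groupoid of objects $(\pi,u)$ equipped with arrows $l_0,\dots,l_j\colon0\to i$ whose image is $g$. Such arrows exist because $u$ is surjective. So the simplicial groupoid $\bE^s_\bullet$ is a \v{C}ech resolution of $\bE^s$, and there is a spectral sequence from $H_*(\bE^s_j)$ to $H_*(\bE^s)$. Both $\alpha_{i,g}$ and $U$ lift to $\bE^s_\bullet$, and they induce commuting endomorphisms of this spectral sequence.

For fixed $j$, the two lifts are isomorphic. The isomorphism is the identity on $\pi$ and sends the new arrow $t$ to $l_0\circ t'$, where $t'$ is the new loop at $0$. After inverting $U$, the map $\alpha_{i,g}$ is therefore invertible on the first page, and hence on the abutment.
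\end{proof}

\begin{cor}\label{cor:marked}
With $H$ as in \eqref{eq:gc}, the following hold.
\begin{enumerate}
\item $H_*(\bE)[U^{-1}]\simeq H[U^{\pm1}]$, and $H\simeq\colim_nH_*(A_n(\Pi))$.
\item The forgetful map $H_*(\bE^s)[U^{-1}]\to H_*(\bE)[U^{-1}]$ is an isomorphism.
\end{enumerate}
\end{cor}
\begin{proof}
By Lemma \ref{lem:arrow}, all of $\pi_0\bM(\Pi)$ acts invertibly on $H_*(\bE)[U^{-1}]$. Multiplication by a fixed surjection carries $\bM(\Pi)$ into $\bE$. Hence $H_*(\bE)[U^{-1}]=H_*(\bM(\Pi))[\pi_0^{-1}]$. The part of rank zero is the homology of the telescope of the groupoids of surjections $F_n\to\Pi$. This telescope is connected because $H$ is, so it is a classifying space for $\colim_nA_n(\Pi)$. This proves (1).

The forgetful functor $\bE^s\to\bE^{s-1}$ has a section, which adjoins the object $s$ together with an arrow $0\to s$ of image $1$. The functor $\alpha_{s,1}$ factors through this section. By Lemma \ref{lem:arrow}, the section is surjective on localized homology. It is also split injective, which proves (2).
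\end{proof}

\subsection{Forested graphs}\label{ss:forest}
A \emph{$\Pi$-graph} is a graph with a base vertex and a principal $\Pi$-bundle trivialized at that vertex. It is \emph{full} if it is connected and its monodromy is surjective.

\begin{defn}
Let $\cK$ be spanned by the isomorphism classes of tuples $(\Gamma,\Phi,S,o)$, where
\begin{itemize}
\item $\Gamma$ is a $\Pi$-graph;
\item $\Phi$ and $S$ are disjoint sets of edges, such that $\Phi$ contains no cycle and $\Gamma\setminus S$ is full;
\item $o$ is an ordering of $\Phi\sqcup S$.
\end{itemize}
Changing $o$ multiplies a generator by the sign of the permutation. The bidegree is $(|S|,|\Phi|)$, and the two differentials are
\begin{align*}
\partial_\Phi(\Gamma,\Phi,S)&=\sum_{e\in\Phi}\pm\big((\Gamma/e,\Phi\setminus e,S)-(\Gamma,\Phi\setminus e,S)\big),\\
\partial_S(\Gamma,\Phi,S)&=\sum_{e\in S}\pm\big((\Gamma,\Phi,S\setminus e)-(\Gamma\setminus e,\Phi,S\setminus e)\big).
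\end{align*}
The sign is $(-1)^{i-1}$ if $e$ is the $i$-th element of $o$. Removing an edge never removes a vertex.
\end{defn}

Operations on different edges commute, so $\cK$ is a first quadrant double complex. Gluing at the base vertex makes it a non-unital commutative differential graded algebra. Let $U$ be the operation of adding a loop at the base vertex, with trivial holonomy and lying outside $\Phi\sqcup S$.

\begin{prop}\label{prop:acyclic}
The total homology of $\cK$ is $\C$, in degree zero, and $U$ acts on it as the identity.
\end{prop}

The proof takes up the rest of \S\ref{ss:forest}. We take homology first for $\partial_S$ and then for $\partial_\Phi$.

\subsubsection{Removing the edges outside the forest}
Regard $\Phi$ as a $\Pi$-graph containing all vertices of $\Gamma$. Then $(\cK,\partial_S)$ is a direct sum over the isomorphism classes of such forests. Fix one, and let $c$ be the number of its components that do not contain the base vertex. Its automorphism group $\Lambda$ is an extension of a finite group by $\Pi^c$.

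Let $\mathfrak{E}$ be the set of edges that could be added to $\Phi$. An element is a pair of vertices, possibly equal, with an isomorphism between their fibers, taken up to reversal. Let $I\subseteq\C[x_e:e\in\mathfrak{E}]$ be spanned by the monomials whose edges make $\Phi$ full. This is a monomial ideal, and it is non-zero because $\Pi$ is finitely generated. The summand of $\cK$ belonging to $\Phi$ is
\[
\Big(I\otimes\textstyle\bigwedge(\C\mathfrak{E})\otimes\det\Phi\Big)_\Lambda ,
\]
and $\partial_S$ is the Koszul differential for the elements $x_e-1$.

The quotient $\C[x_e]/I$ is killed by a monomial, and every monomial acts as the identity on Koszul homology. So its Koszul complex is acyclic, and $I\otimes\bigwedge(\C\mathfrak{E})$ is a resolution of $\C$, with augmentation $x_e\mapsto1$. A connected $\Pi$-graph has finitely many automorphisms, so the basis vectors have finite stabilizers in $\Lambda$. The resolution is therefore projective over $\C[\Lambda]$, and the homology of the summand is $H_*(\Lambda;\det\Phi)$. The operator $U$ is multiplication by some $x_e$, so it acts as the identity.

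\subsubsection{The algebra of forests}
Call a tree \emph{planted} if it contains the base vertex and this vertex is univalent. Call it \emph{free} if it has no base vertex. Summing over all forests, we find that $R=H_*(\cK,\partial_S)$ is the free graded commutative algebra on
\[
P\oplus\big(T\otimes H_*(\Pi)\big).
\]
Here $P$ and $T$ are spanned by the planted and the free trees. Their edges have degree one and are ordered up to sign.

The two operations in $\partial_\Phi$ send monomials to monomials, so they cover the identity of $\C$ on the resolutions above. Hence the induced differential on $R$ is the derivation
\[
\tau\longmapsto\sum_{e}\pm(\tau/e-\tau\setminus e).
\]
When a free tree is cut in two, its label is distributed by the coproduct of $H_*(\Pi)$. A free tree cut off from a planted tree has label $1\in H_0(\Pi)$. It remains to show that $H_*(R)=\C$.

The only generator of degree zero is the free vertex $v$ with label $1$. The planted edge $\rho$ has differential $1-v$. Thus $R\to R/(\rho,v-1)$ is a quasi-isomorphism onto a free algebra whose generators have positive degree. The filtration of the latter by word length is finite in each degree. So it suffices to show that the complex of indecomposables of $R$, for the augmentation $v\mapsto1$, is acyclic.

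\subsubsection{The indecomposables}
In this complex, $T\otimes H_*(\Pi)$ is a subcomplex with quotient $P$. A \emph{leaf edge} is an edge with a univalent endpoint other than the base vertex. The differentials on $T$ and on $P$ are as follows.
\begin{itemize}
\item The free tree with one edge goes to $1-2=-1$ times the free vertex.
\item In every other case, collapsing and deleting a leaf edge cancel.
\item Deleting a non-leaf edge contributes nothing.
\item Collapsing a non-leaf edge gives the collapsed tree, with one exception. Collapsing the edge at the base vertex gives zero unless its other endpoint is bivalent.
\end{itemize}
Labels are preserved. Both $T$ and $P$ split into the span of the paths and the span of the trees with a vertex of valence at least $3$. We show that all four summands are acyclic.

The planted paths span a complex $L$ with one generator $L_j$ for each length $j\ge1$. Its differential is an alternating sum of $j-1$ equal terms. So $L_j\mapsto\pm L_{j-1}$ for even $j$, and $L$ is acyclic.

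Reversing a free path of length $j$ acts by the sign $(-1)^{\lfloor j/2\rfloor}$. The path is therefore non-zero exactly when $j\equiv0,1\pmod 4$. The path of length $4k+1$ maps to plus or minus the path of length $4k$, since it has an odd number of non-leaf edges when $k\ge1$. So the free paths span an acyclic complex.

In any other tree, each leaf is joined to the nearest vertex of valence at least $3$ by a path, which we call its \emph{leg}. Filter by the number of edges that lie on no leg. The associated graded complex is a sum of coinvariants, under finite groups, of shifts of $L^{\otimes k}$, where $k\ge2$ is the number of legs. Hence it is acyclic. This proves Proposition \ref{prop:acyclic}. \qed

\subsection{The discrete theorem}\label{ss:discrete}
We now take the two differentials in the other order.

\begin{lem}\label{lem:E1}
There is an isomorphism of bigraded algebras
\[
H_*(\cK,\partial_\Phi)[U^{-1}]\simeq H[U^{\pm1}]\otimes\Sym\big(H_*(\Pi)[1]\big),
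\]
where $H_j$ has bidegree $(0,j)$ and $H_j(\Pi)[1]$ has bidegree $(1,j)$.
\end{lem}
\begin{proof}
Fix $p=|S|$. Consider the category of pairs $(\Gamma,S)$ with $\Gamma\setminus S$ full, whose morphisms collapse forests disjoint from $S$. The $p$-th column of $\cK$ computes the homology of this category with coefficients in $\det S$. This is the usual cubical decomposition, in which $(\Gamma,\Phi,S)$ is the cube of collapses of subsets of $\Phi$. To verify it, filter both sides by the number of edges of $\Gamma$. The subdivision map then becomes barycentric subdivision for the augmented simplicial complex of forests in $\Gamma\setminus S$, modulo a finite group.

Let $\bP_p$ be the groupoid of the following data: a groupoid $\pi$ on $0,\dots,2p$ as in \S\ref{ss:marked}; a $\Pi$-torsor on $\pi$, trivialized at $0$ and with surjective monodromy; and isomorphisms between its fibers at $2i-1$ and $2i$, for $1\le i\le p$. After ordering and orienting $S$, we can send $(\Gamma,S)$ to the fundamental groupoid of $\Gamma\setminus S$ on the base vertex and the endpoints of $S$. By Lemma \ref{lem:contractible}, this functor to $\bP_p$ is a homotopy equivalence. So the homology of the column is
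\[
\big(H_*(\bP_p)\otimes\mathrm{sgn}\big)_{\Z/2\wr\Sigma_p},
\]
where $\mathrm{sgn}$ is the sign character of $\Sigma_p$.

Taking the monodromy at $0$ and the $p$ identified fibers gives a map $\bP_p\to\bE\times B\Pi^p$. It is equivariant for $\Z/2\wr\Sigma_p$, with $(\Z/2)^p$ acting trivially on the target, and it is compatible with products. On homotopy fibers over $B\Pi^p$ it is $\bE^{2p}\to\bE$. By Corollary \ref{cor:marked} and the Serre spectral sequence, it is an isomorphism on homology after inverting $U$. Taking coinvariants gives the lemma.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:discrete}}
Lemma \ref{lem:E1} describes the first page of a spectral sequence which converges to $\C$, by Proposition \ref{prop:acyclic}. Its first differential is an $H[U^{\pm1}]$-linear derivation. Taking $S$ to be a trivial loop at the base vertex, we see that the generator of $H_0(\Pi)[1]$ maps to $U-1$. Hence the second page is the homology of a Koszul complex
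\[
H\otimes\Sym\big(H_{>0}(\Pi)[1]\big),
\]
whose differential is determined by a graded linear map $H_{>0}(\Pi)\to H$.

Let $\theta_j\colon H_j(\Pi)\to V_j=\pi_jK(\Pi)\otimes\C$ be the induced map to the indecomposables of $H$. Suppose that $j\ge1$ is minimal such that $\theta_j$ is not an isomorphism. The generators of degree less than $j$ cancel in pairs. So the Koszul complex is quasi-isomorphic to $\Sym(V_{\ge j})\otimes\Sym(H_{\ge j}(\Pi)[1])$.

On the second page, the rows below $j$ then contain only the unit. Row $j$ consists of $\operatorname{coker}\theta_j$ in column $0$ and $\ker\theta_j$ in column $1$. These groups survive, which is a contradiction. Therefore
\begin{equation}\label{eq:K}
\pi_jK(\Pi)\otimes\C\simeq H_j(\Pi)\qquad\text{for all }j.
\end{equation}
The theorem follows from \eqref{eq:gc} and Corollary \ref{cor:marked}(1). \qed

\subsection{The main theorem}\label{ss:proof}
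Let $\cO_n^\gen$ be the ring of functions on the components of $G^n$ whose coordinates generate $Q$. The module $\cO_n$ is the direct sum of the corresponding modules for the open subgroups $G'\le G$, compatibly with $U$. By Proposition \ref{prop:stab}, it suffices to prove that
\begin{equation}\label{eq:goal}
\lim_nH^*(A_n;\cO_n^\gen)\simeq\Sym H^{>0}(G).
\end{equation}

\subsubsection{Functors on free groups}
Let $\mathsf{C}$ be the category of finitely generated free groups with a surjection to $Q$. Let $\cO_G(\Pi)=\cO(\Hom_Q(\Pi,G))$, a covariant functor on $\mathsf{C}$. For a complex $Y$ of functors from $\mathsf{C}$ to vector spaces, put
\[
\langle Y\rangle=\RHom_{\mathsf{C}}(Y,\cO_G).
\]
If $Y$ is a functor to spaces, we apply this to its chains. The construction takes homotopy colimits to homotopy limits.

For a finitely generated free group $F$ with any homomorphism to $Q$, let $h_F=\Hom_Q(F,-)$. Then
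\[
\langle h_F\rangle=\cO(\Hom_Q(F,G)).
\]
When $F\to Q$ is onto, this is Yoneda's lemma. In general, fix $E\in\mathsf{C}$. The functor $h_E$ has non-empty values, so $h_F$ is the realization of $h_F\times h_E^{\bullet+1}$, whose terms are representable. The formula follows because $\cO_G(E)^{\otimes(\bullet+1)}$ is a resolution of $\C$.

Call $Y$ \emph{finite} if it is a retract of a bounded below complex whose terms are finite sums of functors $\C[h_F]$. Since $h_F\times h_{F'}=h_{F*F'}$, finite complexes are closed under tensor products and satisfy the K\"unneth formula
\[
\langle Y\otimes Y'\rangle\simeq\langle Y\rangle\otimes\langle Y'\rangle .
\]

Let $\fa(\Pi)=H_1(\Pi)$. As $\Pi$ is free, $\fa[1]$ is the reduced chain complex of $B\Pi$. The bar construction shows that it is finite, and it identifies $\langle B\Pi\rangle$ with the standard complex $\cO(G^\bullet)$. Therefore $H^*\langle\fa[1]\rangle=H^{>0}(G)$.

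\subsubsection{The comparison object}
Let $Z(\Pi)$ be the grouplike $E_\infty$-space obtained from $\Omega^\infty K(\Pi)$ by rationalizing the homotopy groups in positive degrees. It receives a natural map from $\bM(\Pi)$, and its components $Z_n$, $n\in\Z$, are naturally equivalent to each other.

Let $\Pi$ be free. By \eqref{eq:K}, the only non-zero homotopy group of $Z_0(\Pi)$ is $\pi_1$, and its dimension is the rank of $\Pi$. The split injection
\[
\pi_1Z_0(\Pi)\oplus\pi_1Z_0(\Pi')\to\pi_1Z_0(\Pi*\Pi')
\]
is thus an isomorphism. So $\pi_1Z_0$ is an additive functor on free groups with value $\Q$ on $\Z$. Such a functor is isomorphic to $H_1(-;\Q)$.

Hence $Z_0(\Pi)\simeq BH_1(\Pi;\Q)$, and $H_j(Z_0)=\bigwedge^j\fa$. Multiplication by $2$ acts on $H_j$ by $2^j$, so the chains of $Z_0$ split naturally as $\bigoplus_j\bigwedge^j\fa[j]=\Sym(\fa[1])$. In particular each $Z_n$ is finite, and the K\"unneth formula gives
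\begin{equation}\label{eq:Z}
H^*\langle Z_n\rangle\simeq\Sym H^{>0}(G).
\end{equation}

\subsubsection{Bar constructions}
For $\Pi\in\mathsf{C}$, let $\bM^\circ(\Pi)$ and $\bM^\gen(\Pi)$ be the subgroupoids of $\bM(\Pi)$ on which the composite $F\to\Pi\to Q$ is trivial and surjective, respectively. Let $X$ be the telescope of $\bM^\gen$ under left multiplication by $[1]$. It is a right $\bM^\circ$-module, graded by rank as $X=\coprod_{n\in\Z}X_n$. We have
\[
\langle\bM^\circ_n\rangle=R\Gamma\big(A_n;\cO((G^\circ)^n)\big),\qquad
\langle X_n\rangle=\holim_kR\Gamma(A_{n+k};\cO^\gen_{n+k}).
\]
By Proposition \ref{prop:stab}, the cohomology of $\langle X_n\rangle$ is the left side of \eqref{eq:goal}. Since $Z$ is grouplike, there is a natural map of right $\bM^\circ$-modules $X\to Z$.

\begin{lem}\label{lem:bar}
For each $\Pi\in\mathsf{C}$, the map $B(X,\bM^\circ,*)\to B(Z,\bM^\circ,*)$ is an isomorphism on homology.
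\end{lem}
\begin{proof}
The bar spectral sequences start from $\Tor^{H_*(\bM^\circ)}(-,\C)$. The algebra $H_*(\bM^\circ)$ is graded commutative and $\pi_0\bM^\circ$ acts on $\C$ as the identity. So it suffices to show that $H_*(X)\to H_*(Z)$ becomes an isomorphism after inverting $\pi_0\bM^\circ$.

The kernel of $\Pi\to Q$ is finitely generated. Multiplication by a tuple generating it carries $\bM^\gen$ into $\bE$. By Lemma \ref{lem:arrow}, the localization of $H_*(X)$ is therefore $H_*(\bE)[U^{-1}]$. This is $H_*(Z)$ by Corollary \ref{cor:marked}(1).
\end{proof}

\subsubsection{Proof of Theorem \ref{thm:main}}
Let $N_n^*$ be the cohomology of the cone of $\langle Z_n\rangle\to\langle X_n\rangle$. By \eqref{eq:Z}, we must show that it vanishes.

Apply $\langle-\rangle$ to the two bar constructions and take the cone. By Lemma \ref{lem:bar}, we obtain a spectral sequence converging to zero, with
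\[
E_1^{p,*}=\prod_{n\in\Z}\ \prod_{n_1,\dots,n_p\ge0}N_n^*\otimes H^*\langle\bM^\circ_{n_1}\rangle\otimes\dots\otimes H^*\langle\bM^\circ_{n_p}\rangle .
\]
The K\"unneth formula applies to $\bM^\circ_m$ and $\bM^\gen_m$ because $A_m$ is of type $FP_\infty$. It passes to the telescope because the towers are eventually constant in each degree.

The right action of $\bM^\circ_m$ gives coaction maps on $H^*\langle X\rangle$, $H^*\langle Z\rangle$ and $N^*$. Consider their components with values in $(-)\otimes H^0\langle\bM^\circ_m\rangle$. On both $H^*\langle X\rangle$ and $H^*\langle Z\rangle$, this component is
\begin{equation}\label{eq:coaction}
y\longmapsto U^my\otimes1 ,
\end{equation}
and $U$ is invertible. For $X$ this is \eqref{eq:local}; left and right multiplication by $[1]$ agree on cohomology, by the symmetry of $\bM$. For $Z$, the action factors through $Z_m$, and $H^0\langle Z_m\rangle=\C$.

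Suppose that $N^*\ne0$, and let $q$ be its lowest degree. Then $E_2^{0,q}$ survives, so it is zero. It consists of the families $(y_n)\in\prod_nN^q_n$ such that the coaction sends $y_{n+m}$ to $y_n\otimes1$ for all $n$ and $m$.

On the other hand, there is an exact sequence compatible with the coaction,
\[
H^q\langle X\rangle\to N^q\to H^{q+1}\langle Z\rangle .
\]
Let $N'$ be the image of the first map if that image is non-zero, and $N'=N^q$ otherwise. Then $N'$ is a non-zero graded subspace on which $U$ is invertible and \eqref{eq:coaction} holds. For any non-zero $y\in N'_0$, the family $(U^{-n}y)_n$ is a non-zero element of $E_2^{0,q}$. This contradiction proves \eqref{eq:goal}.

The group $G$ enters the isomorphism only through the functor $\cO_G$, which gives the asserted equivariance. \qed

\subsection{Special cases}\label{ss:ex}

\subsubsection{Proof of Corollary \ref{cor:red}}
For reductive $G$ we have $H^{>0}(G)=0$, so the first statement is Theorem \ref{thm:main} with $d=3$. The ring $\cO(G^n\hq G)$ is a direct summand of the $A_n$-module $\cO_n$. For any complex $\Out(F_n)$-module $V$ and $n\ge2$, inflation $H^*(\Out(F_n);V)\to H^*(A_n;V)$ is injective. This follows from the transfer, as $\chi(F_n)=1-n\ne0$; see \cite{Ka}. The second statement follows. \qed

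\subsubsection{Tautological bundles}
Let $L$ be a reductive group, possibly disconnected, and $V$ a finite dimensional representation. Let $\mathcal{V}_n$ be the vector bundle on $L^n$ whose fiber at $\rho$ is dual to the space of cocycles $Z^1(F_n;V^*_\rho)$. Let $L^n_\gen\subseteq L^n$ be the union of the components whose coordinates generate $L/L^\circ$.

For $G=L\ltimes V^*$ we have $\cO(G^n)=\Gamma(L^n,\Sym\mathcal{V}_n)$ and $H^j(G)=(\bigwedge^jV)^L$. In the range of Theorem \ref{thm:main}, we obtain
\[
H^*\big(A_n;\Gamma(L^n_\gen,\Sym\mathcal{V}_n)\big)\simeq\Sym\Big(\bigoplus_{j>0}\big(\textstyle\bigwedge^jV\big)^L[-j]\Big).
\]
Equivariance for the scalars on $V$ shows that, in this range, $\Sym^k\mathcal{V}_n$ has cohomology only in degree $k$. The range does not depend on $k$.

For $V=\operatorname{Lie}(L)^*$, the bundle $\mathcal{V}_n$ is the cotangent bundle of $L^n$. For finite $L$, the formula computes the cohomology of the congruence subgroup $A_n(L)$ with coefficients in symmetric powers of the twisted relative homology of the rose.

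\subsubsection{An example}
Since the range in Corollary \ref{cor:red} does not depend on $G$, we may let $G$ grow with $n$. For $G=\mathbb{G}_m^n$, the ring $\cO(G^n)$ is the permutation module on the set of integral $n\times n$ matrices. It contains $\C[\GL_n(\Z)]$ as a direct summand, and therefore
\[
H^q\big(\Aut(F_n);\C[\GL_n(\Z)]\big)=0\qquad\text{for }n\ge6q+3 .
\]

\end{document}
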